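\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\rel}{\ \mathrm{rel}\ }
\newcommand{\id}{\mathrm{id}}

\title[The homeomorphism problem in dimension three]
{The homeomorphism problem for 3-dimensional polyhedra is unsolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact 3-dimensional polyhedron that no algorithm can recognize up to homeomorphism. It is a 3-manifold except along finitely many closed surfaces, where three sheets meet. We also show that the homeomorphism problem is unsolvable for simply connected 3-dimensional polyhedra, and that the mapping class group of a 3-dimensional polyhedron need not be finitely generated.
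\end{abstract}

\maketitle

\begin{small}
\textbf{2020 Mathematics Subject Classification}: 57Q05; 03D35, 20F10, 57K20, 57K30.

\textbf{Keywords}: homeomorphism problem, polyhedron, compression body, mapping class group.
\end{small}

\section*{Introduction}

This paper is about deciding whether two given spaces of dimension three are homeomorphic.

A \emph{polyhedron} is the underlying space of a finite simplicial complex. The \emph{homeomorphism problem} in dimension $d$ asks for an algorithm that takes two finite simplicial complexes of dimension at most $d$ and decides whether their polyhedra are homeomorphic. For $d\le 2$ there is such an algorithm, see Whittlesey \cite{Whi58} and \'O D\'unlaing-Watt-Wilkins \cite{OWW00}. For $d\ge 4$ there is none, since Markov \cite{Mar58} constructed a closed 4-manifold that cannot be recognized.

In dimension three the known answers are positive. There are algorithms for closed orientable 3-manifolds, see Scott-Short \cite{SS14} and Kuperberg \cite{Kup19}. There are also algorithms for the equivalence of spatial graphs in $S^3$, due to Friedl-Munser-Quintanilha-Santos Rego \cite{FMQS24}, and of genus two surfaces in $S^3$, due to Baroni \cite{Bar23}. To our knowledge the problem for arbitrary polyhedra of dimension three, the only dimension left, has remained open. It is not settled by the fact that every finitely presented group is the fundamental group of such a polyhedron, for this already holds in dimension two.

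A \emph{foam} is a polyhedron in which every point has a neighborhood homeomorphic to $\R^3$ or to $Y\times\R^2$, where $Y$ is the open cone on three points. Thus a foam differs from a closed 3-manifold only in that three sheets meet along some closed surfaces. Our aim is to prove that the homeomorphism problem is unsolvable in dimension three, even when both spaces are foams and one of them is fixed.

\vspace{1em}

We borrow one device from the method by which Koda \cite{Kod15} proved that the symmetry group of a spatial graph in $S^3$ is finitely presented. He cuts the exterior along compressing disks, so that each piece carries marked disks, called \emph{spots}, on its boundary. Pushing a spot around a boundary loop extends over the piece, and a Birman exact sequence shows that these pushes account for the difference between the spotted and unspotted mapping class groups. This builds on work of McCullough \cite{McC91}.

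We use such spot pushes to produce homeomorphisms. Our pieces are compression bodies, which become products with spots when cut along disks. We glue two of them by a double covering of their boundaries. A spot can then be pushed on both sides at once, and each side forgets a different part of the motion. The effect is that a push along a loop in a surface $S'$ is remembered only modulo the kernel of a branched double cover $S'\to S$. A chain of such pieces remembers the loop only as an element of a prescribed finitely presented group.

Three other ingredients have well-known precedents. Encoding a word problem by pairs of elements with the same image in a quotient goes back to Mihailova \cite{Mih58}. Imposing relators by making surface diffeomorphisms act trivially is familiar from Gompf \cite{Gom95} and Amor\'os-Bogomolov-Katzarkov-Pantev \cite{ABKP00}. Lifting mapping classes through a branched cover and then forgetting marked points occurs in Birman-Hilden \cite{BH73} and Bartholdi-Nekrashevych \cite{BN06}.

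\vspace{1em}

Here is the plan. Section \ref{sec:prelim} reviews spot pushing and realizes finitely presented groups by branched double covers. In Section \ref{sec:block} we attach a foam with boundary to such a cover and study the pushes that extend over it. Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}: there is a foam $X$ such that no algorithm decides whether a given foam is homeomorphic to $X$. Theorem \ref{thm:sc} gives a version for simply connected polyhedra of a single homotopy type. In Section \ref{sec:sym} we turn to symmetry groups. Mapping class groups of compact orientable 3-manifolds are finitely presented, by Hatcher-McCullough \cite{HM90} and geometrization (see the survey \cite{Bad26}). Theorem \ref{thm:nfg} shows that those of foams need not even be finitely generated. Our polyhedra do not embed in 3-manifolds, and we make no claim about the equivalence problem for surfaces or handlebodies in $S^3$.

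\vspace{1em}

Isotopies of surfaces are smooth, while homeomorphisms of polyhedra are topological. By E.~M.~Brown \cite{Bro69}, homeomorphic polyhedra of dimension three are PL homeomorphic, so our unsolvability results hold for PL homeomorphism as well.

\begin{notation}
We write $\MCG(X)$ for the group of isotopy classes of self-homeomorphisms of $X$, and $\MCG(X\rel Z)$ when maps and isotopies fix $Z$ pointwise. A subscript $+$ restricts to orientation-preserving maps. Two homomorphisms into a group are \emph{conjugate} if they differ by an inner automorphism of that group. A map of connected spaces induces a homomorphism of fundamental groups that is well defined up to conjugacy.
\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Foams}

A \emph{foam with boundary} is defined like a foam, with the half-space allowed as a third local model. The \emph{singular set} consists of the points modeled on the branching plane of $Y\times\R^2$. It is a disjoint union of closed surfaces, which we call the \emph{singular surfaces}. It is detected by local homology, so every homeomorphism preserves it.

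All our foams are obtained by attaching compact 3-manifolds to closed surfaces by covering maps of boundary components. Such a space is a polyhedron: triangulate the surfaces, lift the triangulations, and extend them over the 3-manifolds.

\subsection{Pushing a spot}

Let $F$ be a closed oriented surface. A \emph{spot} is a parametrized disk $D\subset F$. Let $\Fr(F)$ be the bundle of oriented frames, and let $\Pi(F)$ be its fundamental group, based at the frame at the center of $D$. We fix a base point $o\in\partial D$ and write $\xi\mapsto\bar\xi$ for the projection $\Pi(F)\to\pi_1(F,o)$. This map is onto, and its kernel is generated by the class of a fiber, which is central.

The space of orientation-preserving embeddings of a disk in $F$ is homotopy equivalent to $\Fr(F)$. This gives the Birman exact sequence
\begin{equation}\label{eq:birman}
\Pi(F)\xrightarrow{\ P\ }\MCG(F\rel D)\longrightarrow\MCG_+(F)\longrightarrow 1,
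\end{equation}
see \cite[Section 4.2]{FM12}. Here $P(\xi)$ is the end of an isotopy of $F$ that drags $D$ along the loop $\xi^{-1}$. It acts on $\pi_1(F,o)$ as conjugation by $\bar\xi$. The class of a fiber is sent to a Dehn twist about $\partial D$.

Fix a solid torus $V$, and divide $\partial V$ into a disk and a one-holed torus $T$. Fix a homotopy equivalence $\lambda\colon V\to S^1$ that sends the disk to the base point, and write $\pi_1(S^1)=\langle t\rangle$. Put
\[
F^T=(F\setminus\Int D)\cup T .
\]
Extending by the identity on $T$, we regard $P(\xi)$ as an element of $\MCG(F^T\rel T)$. A homomorphism $\theta\colon\pi_1(F,o)\to Q$ determines a homomorphism
\[
\theta^T\colon\pi_1(F^T,o)\to Q*\langle t\rangle,
\]
which is given by $\theta$ on loops in $F\setminus\Int D$ and by $\lambda_*$ on loops in $T$. This is well defined because both kill $\partial D$.

\begin{lemma}\label{lem:detect}
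Let $\theta\colon\pi_1(F,o)\to Q$ be an epimorphism onto a non-trivial group with trivial center. If $\theta^T\circ P(\xi)_*$ is conjugate to $\theta^T$, then $\theta(\bar\xi)=1$.
\end{lemma}

\begin{proof}
Put $w=\theta(\bar\xi)$, and let $u\in Q*\langle t\rangle$ be a conjugating element. The group $\pi_1(T)$ is fixed by $P(\xi)_*$ and maps onto $\langle t\rangle$. So $u$ commutes with $t$, and hence $u\in\langle t\rangle$. The group $\pi_1(F\setminus\Int D)$ maps onto $Q$, so $uqu^{-1}=wqw^{-1}$ for all $q\in Q$. A non-trivial power of $t$ conjugates no non-trivial element of $Q$ into $Q$. Therefore $u=1$, and $w$ is central in $Q$.
\end{proof}

\subsection{Branched double covers and finitely presented groups}

\begin{lemma}\label{lem:covers}
Let $Q_0$ be a non-trivial finitely presented group. There are closed oriented surfaces $S$ and $S'$, of genera $n\ge2$ and $2n$, and double covers $g_0,\dots,g_k\colon S'\to S$, each with two branch points, with the following properties. Each $g_{i*}\colon\pi_1(S')\to\pi_1(S)$ is onto, and the kernels $N_i=\ker g_{i*}$ satisfy
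\[
\pi_1(S')/N_0N_1\cdots N_k\cong Q_0*\Z .
\]
\end{lemma}

\begin{proof}
Write $Q_0=\langle x_1,\dots,x_m\mid r_1,\dots,r_s\rangle$ and put $n=m+1$. Let $S^\circ$ be an oriented surface of genus $n$ with one boundary circle. Let $\sigma$ be a reflection of this circle, and take one of its two fixed points as base point. Then $\pi_1(S^\circ)$ is free on standard generators $a_0,b_0,\dots,a_m,b_m$. Let $c=\prod[a_j,b_j]$ be the boundary class.

Form $S'$ by gluing two copies $S^\circ_L$ and $S^\circ_R$ along their boundaries by $\sigma$. Form the closed surface $S$ from $S^\circ$ by identifying $x$ with $\sigma(x)$ for every boundary point $x$. The map $g\colon S'\to S$ that is the quotient map on each half is a double cover, branched at the two fixed points of $\sigma$. We choose smooth structures in which it is $z\mapsto z^2$ near these points.

Let $\varphi$ be a diffeomorphism of $S^\circ$ that is the identity near the boundary. Precompose $g$ with the map that is $\varphi$ on $S^\circ_L$ and the identity on $S^\circ_R$, and call the result $g_\varphi$. It induces a surjection onto $\pi_1(S)=\pi_1(S^\circ)/\langle\!\langle c\rangle\!\rangle$. The kernel is normally generated by $c_L$ and the elements $y_L\,\varphi_*(y)_R^{-1}$ with $y\in\pi_1(S^\circ)$. So if we put $g_0=g$ and $g_i=g_{\varphi_i}$, then
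\begin{equation}\label{eq:coinv}
\pi_1(S')/N_0\cdots N_k\cong
\pi_1(S)\big/\langle\!\langle\, y\,\varphi_{i*}(y)^{-1}\mid y\in\pi_1(S^\circ),\ 1\le i\le k\,\rangle\!\rangle .
\end{equation}
For each $i$ it suffices to let $y$ run through a generating set.

We take $k=n+s$. The first $n$ diffeomorphisms are the Dehn twists given by $b_j\mapsto b_ja_j$, with the other generators fixed. Their relations in \eqref{eq:coinv} kill exactly the $a_j$. What remains is the free group on the images $x_0,\dots,x_m$ of $b_0,\dots,b_m$. This is the fundamental group of a handlebody with meridians $a_0,\dots,a_m$, whose boundary is the union of $S^\circ$ and a disk.

Cut this handlebody along the meridian disk of $a_0$, push one of the two resulting spots along a boundary loop representing $r_l$, and glue back. The loop can be chosen to miss the other spot and the complement of $S^\circ$. This handle slide restricts to a diffeomorphism of $S^\circ$. On the free group it multiplies $x_0$ by $r_l^{\pm1}$ and fixes $x_1,\dots,x_m$. We take these $s$ slides as the remaining $\varphi_i$. They impose exactly the relations $r_l=1$, so the group \eqref{eq:coinv} is $Q_0*\langle x_0\rangle$.
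\end{proof}

Since the $N_i$ are normal subgroups, the lemma holds for any choice of base point.

\section{The foam of a branched double cover}\label{sec:block}

In this section $g\colon S'\to S$ is one of the covers in Lemma \ref{lem:covers}.

\subsection{Two compression bodies}

Let $D'\subset S'$ be a spot that $g$ maps diffeomorphically onto a spot $D\subset S$ missing the branch points. Write $g^{-1}(D)=D'\sqcup D''$. Let $E_1$ and $E_2$ be small round disks about the branch points, disjoint from each other and from $D$, and put $E_j'=g^{-1}(E_j)$. Using the spots $D$ and $D'$, set
\[
\Sigma=S^T,\qquad \Sigma'=(S')^T .
\]

Let $C$ be obtained from $\Sigma\times[0,1]$ by attaching a 1-handle $D^2\times[0,1]$ along $E_1\times\{1\}$ and $E_2\times\{1\}$. Let $C'$ be obtained from $\Sigma'\times[0,1]$ by attaching a 1-handle along $E_1'\times\{1\}$ and $E'_2\times\{1\}$, and attaching the solid torus $V$ along $D''\times\{1\}$ by the disk $\partial V\setminus\Int T$. Both are orientable compression bodies. We identify their negative boundaries $\Sigma\times\{0\}$ and $\Sigma'\times\{0\}$ with $\Sigma$ and $\Sigma'$. The positive boundaries are
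\begin{align*}
\partial_+C&=\bigl(S\setminus\Int(D\cup E_1\cup E_2)\bigr)\cup T\cup(\text{an annulus}),\\
\partial_+C'&=\bigl(S'\setminus\Int(D'\cup D''\cup E'_1\cup E'_2)\bigr)\cup T\cup T\cup(\text{an annulus}).
\end{align*}
We choose the attaching maps compatibly with $g$. In particular, the map $(z,\tau)\mapsto(z^2,\tau)$ between the two 1-handles agrees with $g$ on the attaching disks. There is then an unbranched double covering
\[
\partial_+C'\longrightarrow\partial_+C
\]
which is $g$ on the first part, the identity on each copy of $T$, and $(z,\tau)\mapsto(z^2,\tau)$ on the annulus.

Let $A(g)$ be the space obtained by attaching $C'$ to $C$ by this covering. It is a foam with boundary $\Sigma'\sqcup\Sigma$. Its only singular surface is $\partial_+C$, of genus $n+2$, where one sheet from $C$ meets two sheets from $C'$. The two arcs $\{o\}\times[0,1]$, in $C'$ and in $C$, join to form an arc from $\Sigma'$ to $\Sigma$. We call it the \emph{base arc} and use it to identify base points.

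\subsection{Pushes that extend}

\begin{lemma}\label{lem:extend}
Let $\xi\in\Pi(S')$. There is a self-homeomorphism of $A(g)$ that preserves $C$ and $C'$, is the identity on $T\times[0,1]$ in both, and restricts to $P(\xi)$ on $\Sigma'$. If $g_*(\bar\xi)=1$, then it can be chosen to be the identity on $\Sigma$.
\end{lemma}

\begin{proof}
Represent $\xi^{-1}$ by a loop $\gamma$ of frames over $S'\setminus(E_1'\cup E_2')$. There $g$ is a local diffeomorphism, so $g(\gamma)$ is a loop of frames over $S\setminus(E_1\cup E_2)$. Let $h_\tau$ be an isotopy of $S$, starting at the identity and supported away from $E_1\cup E_2$, that drags $D$ along $g(\gamma)$. Thus $h_1$ is the identity on $D$.

Lift $h_\tau$ to an isotopy $h'_\tau$ of $S'$ starting at the identity. It drags $D'$ along the closed loop $\gamma$. Hence $h_1'$ is the identity on $D'$ and represents $P(\xi)$. It commutes with the covering involution, so it is the identity on $D''$. It is also the identity on $E_1'\cup E_2'$.

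Extend $h_1$ and $h'_1$ to $\Sigma$ and $\Sigma'$ by the identity on $T$. The products $h_1\times\id$ and $h_1'\times\id$ fix all the attaching disks, so they extend by the identity over the 1-handles and $V$. The resulting homeomorphisms of $C$ and $C'$ are compatible with the covering $\partial_+C'\to\partial_+C$. This proves the first assertion.

Now suppose that $g_*(\bar\xi)=1$. Then the class of $g(\gamma)$ in $\Pi(S)$ is a power of the fiber class. We change $\gamma$ so that this power is zero. In a chart where $g(z)=z^2$, take a circle surrounding $E_1'$ and give it the constant frame. This loop is null-homotopic in $\Fr(S')$. The derivative of $g$ is multiplication by $2z$, so the image frame makes one full turn, over a loop that lies in a disk of $S$. Hence the image loop represents the fiber class in $\Fr(S)$. Join this loop to the base frame by a path missing $E_1'\cup E_2'$, and multiply $\gamma$ by a suitable power of it. The class of $\gamma$ in $\Pi(S')$ is unchanged, and $g(\gamma)$ becomes trivial in $\Pi(S)$.

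With this choice, $h_1$ is isotopic to the identity relative to $D$, by \eqref{eq:birman}. The isotopy may move $E_1$ and $E_2$. Replace $h_1\times\id$ on $\Sigma\times[0,1]$ by the trace of this isotopy, with the identity at level $0$ and $h_1$ at level $1$. The 1-handle is attached at level $1$, where nothing has changed. So we again obtain a homeomorphism of $A(g)$, and it is the identity on $\Sigma$.
\end{proof}

\subsection{The fundamental group}

Let $\iota'\colon\pi_1(\Sigma')\to\pi_1(A(g))$ and $\iota\colon\pi_1(\Sigma)\to\pi_1(A(g))$ be induced by the inclusions.

\begin{lemma}\label{lem:pi1}
\leavevmode
\begin{enumerate}
\item For every $y\in\pi_1(\Sigma')$ there is $y_1\in\pi_1(\Sigma)$ with $\iota'(y)=\iota(y_1)$.
\item There is a homomorphism $\rho_g\colon\pi_1(A(g))\to\pi_1(S)*\langle t\rangle$ with $\rho_g\circ\iota'=(g_*)^T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent $y$ by a loop missing the disks $D''$, $E_1'$ and $E_2'$, and slide it up to $\Sigma'\times\{1\}$. There it lies in $\partial_+C'$ and is identified with a loop in $\Sigma\times\{1\}\subset C$. Slide that loop down to $\Sigma$. The base point travels along the base arc.

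(2) We define a map from $A(g)$ to the wedge $S\vee S^1$, formed at $o$. Let $\kappa\colon S\to S$ collapse $D$ to $o$ and be homotopic to the identity relative to $o$.

On $\Sigma\times[0,1]$, project to $\Sigma$, and then apply $\kappa$ on $S\setminus\Int D$ and $\lambda$ on $T$. Extend this over the 1-handle of $C$ by any map $\mu$, which is possible as $S$ is connected. On $\Sigma'\times[0,1]$, project to $\Sigma'$, and then apply $\kappa\circ g$ on $S'\setminus\Int D'$ and $\lambda$ on $T$. This is constant on $D''\times\{1\}$, so it extends over $V$ by $\lambda$. Extend it over the 1-handle of $C'$ by $(z,\tau)\mapsto\mu(z^2,\tau)$.

The maps on $C$ and $C'$ are compatible with the covering. The resulting map on $A(g)$ induces the required homomorphism.
\end{proof}

\section{The homeomorphism problem in dimension three}\label{sec:main}

Let $Q_0$ be a non-trivial finitely presented group and put $Q=Q_0*\Z$. Being a non-trivial free product, $Q$ has trivial center. Take $g_0,\dots,g_k$ as in Lemma \ref{lem:covers}, and let $\theta\colon\pi_1(S')\to Q$ be the epimorphism with kernel $N_0\cdots N_k$. Choose one small spot $D'\subset S'$ that serves for all the $g_i$. Then every $A(g_i)$ has the same surface $\Sigma'$ as a boundary component.

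\subsection{A chain of foams}

Let $G_i$ be the double of $A(g_i)$ along $\Sigma$. Its boundary consists of two copies of $\Sigma'$. Let $G$ be obtained by gluing $G_0,\dots,G_k$ end to end by the identity of $\Sigma'$. It is a connected foam with two boundary components $\partial_0G$ and $\partial_1G$, each identified with $\Sigma'$. The base arcs join to form an arc $\alpha$ from $\partial_0G$ to $\partial_1G$.

\begin{lemma}\label{lem:chain-extend}
If $\xi\in\Pi(S')$ and $\theta(\bar\xi)=1$, then there is a self-homeomorphism of $G$ that is the identity on $\partial_0G$ and restricts to $P(\xi)$ on $\partial_1G$. It fixes $\alpha$ pointwise and preserves every singular surface.
\end{lemma}

\begin{proof}
Consider the pairs $(\xi,\eta)\in\Pi(S')\times\Pi(S')$ for which some self-homeomorphism of $G_i$ restricts to $P(\xi)$ and $P(\eta)$ on the two ends, fixes the base arcs pointwise, and preserves both singular surfaces. These pairs form a subgroup. By isotoping in collars relative to $T$, we may prescribe the representatives of $P(\xi)$ and $P(\eta)$.

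Using the same homeomorphism from Lemma \ref{lem:extend} on both halves of $G_i$, we see that the subgroup contains every pair $(\xi,\xi)$. Using the last assertion of that lemma on one half and the identity on the other, we see that it contains $(1,\nu)$ whenever $\bar\nu\in N_i$. So it contains $(\xi,\xi\nu)$ for all such $\xi$ and $\nu$.

If $\theta(\bar\xi)=1$, we can write $\xi=\nu_0\nu_1\cdots\nu_k$ with $\bar\nu_i\in N_i$. Realize the pair $(\nu_0\cdots\nu_{i-1},\,\nu_0\cdots\nu_i)$ on $G_i$, and glue these homeomorphisms together.
\end{proof}

\begin{lemma}\label{lem:chain-pi1}
With base points identified along $\alpha$, the inclusions of $\partial_0G$ and $\partial_1G$ induce the same homomorphism $j\colon\pi_1(\Sigma')\to\pi_1(G)$. There is a homomorphism $\rho\colon\pi_1(G)\to Q*\langle t\rangle$ with $\rho\circ j=\theta^T$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:pi1}(1) to both halves of $G_i$. The two copies of an element $y$ at the ends of $G_i$ are then equal to the same element $y_1$ of the middle surface. This gives the first assertion.

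Since $N_i\subset\ker\theta$ and $g_{i*}$ is onto, we can write $\theta=\theta_i\circ g_{i*}$. On each of the two copies of $A(g_i)$ take the homomorphism $(\theta_i*\id)\circ\rho_{g_i}$. These agree on the middle surface of $G_i$, and they restrict to $\theta^T$ on every copy of $\Sigma'$. By van Kampen's theorem they define $\rho$.
\end{proof}

\subsection{An unrecognizable foam}

Let $H$ be a handlebody with $\partial H=\Sigma'$. For $\xi\in\Pi(S')$, let $X_\xi$ be obtained by attaching $G$ to $H$, using the identity on $\partial_0G$ and $P(\xi)$ on $\partial_1G$. This is a connected foam. Its singular surfaces are $\partial H$, of genus $2n+1$, and $2(k+1)$ surfaces of genus $n+2$. We write $X_1$ for the foam given by the identity element of $\Pi(S')$.

\begin{proposition}\label{prop:key}
The following are equivalent.
\begin{enumerate}
\item $\theta(\bar\xi)=1$.
\item $X_\xi$ is homeomorphic to $X_1$.
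\item The pairs $(X_\xi\setminus\Int H,\partial H)$ and $(X_1\setminus\Int H,\partial H)$ are homeomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1). The homeomorphism of Lemma \ref{lem:chain-extend} and the identity of $H$ together define a homeomorphism $X_\xi\to X_1$. This gives (2).

Assume (2). Since $n\ge2$, the surface $\partial H$ is the only singular surface of genus $2n+1$, so it is preserved. Its complement has the two components $\Int H$ and $G\setminus\partial G$, and only the first is a manifold. This gives (3).

Assume (3). Let $\Phi$ be a homeomorphism of the pairs, and let $f$ be its restriction to $\partial H$. In $X_\xi\setminus\Int H$ the surface $\partial H$ has a collar on each of its two sides. Pushing it into these collars gives maps
\[
s_0,s_1\colon\partial H\to G\setminus\partial G .
\]
Up to conjugacy they induce $j$ and $j\circ P(\xi)_*^{-1}$. Define $s_0'$ and $s_1'$ in the same way for $X_1$. Both of these induce $j$, by Lemma \ref{lem:chain-pi1}.

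For small $\varepsilon$, the map $\Phi$ sends the two collars $\partial H\times(0,\varepsilon]$ into the two collars in $X_1$, one into each. Projecting $\Phi(\,\cdot\,,\tau)$ to $\partial H$ for $0\le\tau\le\varepsilon$ gives a homotopy starting at $f$. Hence $\Phi\circ s_0$ and $\Phi\circ s_1$ are homotopic in $G\setminus\partial G$ to $s_0'\circ f$ and $s_1'\circ f$, in some order. The last two maps induce conjugate homomorphisms, and therefore so do $s_0$ and $s_1$.

Thus $j\circ P(\xi^{-1})_*$ is conjugate to $j$. Applying $\rho$, we find that $\theta^T\circ P(\xi^{-1})_*$ is conjugate to $\theta^T$. Lemma \ref{lem:detect} now gives (1).
\end{proof}

\begin{lemma}\label{lem:effective}
There is an algorithm that takes a word $w$ in the generators of $Q_0$ and returns a triangulation of $X_\xi$, for some $\xi$ such that $\theta(\bar\xi)$ is the element represented by $w$.
\end{lemma}

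\begin{proof}
Fix a triangulation $K$ of $\Sigma'$ with $o$ as a vertex. Extend it over $H$. Also triangulate $G$ so that both boundary components carry $K$ and $\alpha$ is a subcomplex. For each letter $x\in\{x_1^{\pm1},\dots,x_m^{\pm1}\}$, choose $\xi_x\in\Pi(S')$ with $\theta(\bar\xi_x)=x$ and a PL representative $f_x$ of $P(\xi_x)$. Triangulate $\Sigma'\times[0,1]$ so that the bottom carries $K$, the top carries $f_x^{-1}(K)$, and $\{o\}\times[0,1]$ is a subcomplex. Identify the top with $K$ by $f_x$. These finitely many data do not depend on $w$.

Given $w$, let $\xi$ be the corresponding product of the $\xi_x$. Glue $\partial_0G$ to $\partial H$. Insert between $\partial_1G$ and $\partial H$ a stack of the cylinders, one for each letter, in the order that realizes $P(\xi)$. The stack is a collar, so the resulting space is $X_\xi$. Two barycentric subdivisions make the result a simplicial complex.
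\end{proof}

\begin{theorem}\label{thm:main}
There is a connected foam $X$ such that no algorithm decides, for a given triangulated foam, whether it is homeomorphic to $X$. In particular, the homeomorphism problem for polyhedra of dimension three is unsolvable.
\end{theorem}

\begin{proof}
By Novikov \cite{Nov55} and Boone \cite{Boo59}, there is a finitely presented group $Q_0$ with unsolvable word problem. Carry out the construction for this group and put $X=X_1$. By Lemma \ref{lem:effective} and Proposition \ref{prop:key}, a word $w$ can be converted effectively into a triangulated foam that is homeomorphic to $X$ if and only if $w=1$ in $Q_0$.
\end{proof}

Any two triangulations of $X$ are related by finitely many stellar subdivisions and their inverses, by \cite{Bro69} and the Alexander-Newman theorem (see \cite{Lic99}).

\begin{corollary}
The number of these moves needed to pass between two triangulations of $X$ is not bounded by any computable function of their numbers of simplices.
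\end{corollary}

\begin{proof}
Given such a bound, we could recognize $X$ by trying all sequences of moves of at most that length, starting from a fixed triangulation.
\end{proof}

\begin{example}
Let $Q_0=\langle x_1\mid x_1^p\rangle$ with $p\ge2$. Then $n=2$ and $k=3$, so each $X_\xi$ has one singular surface of genus five and eight of genus four. Choose $\xi$ with $\theta(\bar\xi)=x_1$. The foams $X_{\xi^l}$ are built from the same pieces and differ only in one gluing map. By Proposition \ref{prop:key}, $X_{\xi^l}$ is homeomorphic to $X_1$ exactly when $p$ divides $l$.
\end{example}

\subsection{The simply connected case}

If we allow further singularities, the homotopy type can be made to carry no information.

\begin{theorem}\label{thm:sc}
There is a simply connected polyhedron $\hat X$ of dimension three such that no algorithm decides, for a given triangulated polyhedron of dimension three that is homotopy equivalent to $\hat X$, whether it is homeomorphic to $\hat X$.
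\end{theorem}

\begin{proof}
Let $Q_0$ have unsolvable word problem. Since $P(\xi)$ fixes $o$, the arc $\alpha$ closes up to a circle in $X_\xi$. Form $\hat X_\xi$ from $X_\xi\setminus\Int H$ by attaching a cone on each singular surface of $X_\xi$, including $\partial H$, and attaching a disk along this circle. A triangulation is computable as in Lemma \ref{lem:effective}. Put $\hat X=\hat X_1$.

Collapsing the cone on $\partial H$ to a point is a homotopy equivalence, and the quotient does not depend on $\xi$. So all the $\hat X_\xi$ are homotopy equivalent. The fundamental group of a compression body is generated by that of its positive boundary. Hence $\pi_1(\partial_+C)\to\pi_1(A(g_i))$ is onto, and $G$ becomes simply connected once its singular surfaces are coned off. Collapsing $\partial G$ to a point then creates an infinite cyclic fundamental group generated by $\alpha$, which the disk kills. Thus $\hat X_\xi$ is simply connected.

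If $\theta(\bar\xi)=1$, the homeomorphism given by Lemma \ref{lem:chain-extend} extends over the cones and the disk. So $\hat X_\xi$ is homeomorphic to $\hat X$.

Conversely, a homeomorphism $\hat X_\xi\to\hat X$ preserves the interior of the disk, which is the set of points of local dimension two. In the complement of this open disk, the non-manifold points are the singular surfaces and the isolated cone points. The open cones are those components of the complement of the surfaces that contain a cone point, so they are permuted. The surface $\partial H$ is again distinguished by its genus. Hence condition (3) of Proposition \ref{prop:key} holds, and $\theta(\bar\xi)=1$. We conclude as in Theorem \ref{thm:main}.
\end{proof}

\section{The symmetry groups of foams}\label{sec:sym}

We keep the notation of Section \ref{sec:block}. Call a compact orientable 3-manifold with non-empty boundary \emph{simple} if it is irreducible and boundary-irreducible and contains no essential annulus or torus. Every closed orientable surface of positive genus is the boundary of a simple manifold. For the torus take the figure-eight knot exterior, and in higher genus drill a suitable arc out of a handlebody, see Myers \cite{Mye93}. The mapping class group of a simple manifold is finite, by Johannson \cite[Section 27]{Joh79}.

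Let $W$, $W_1$ and $W_2$ be simple manifolds bounded by $\Sigma$, by $S'$ and by a torus, respectively. Let $W'$ be the boundary connected sum of $W_1$ and $W_2$ along the spot $D'$, so that $\partial W'=\Sigma'$.

\begin{lemma}\label{lem:cap}
The image of $\MCG(W')$ in $\MCG(\Sigma')$ contains $P(\Pi(S'))$ as a subgroup of finite index.
\end{lemma}

\begin{proof}
An isotopy of $S'$ that drags the spot extends over a collar of $\partial W_1$. Its end extends over $W_2$ by the identity. So the image contains $P(\Pi(S'))$.

Both $W_1$ and $W_2$ are irreducible and boundary-irreducible. Hence $D'$ is the only essential disk in $W'$ up to isotopy. This is the outermost disk argument of \cite[Lemma 3.1]{Kod15}, which is stated there for two non-trivial knot exteriors and uses only these two properties. So every self-homeomorphism of $W'$ is isotopic to one that preserves $D'$. It then preserves $W_1$ and $W_2$, whose boundaries have different genera.

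Its boundary map therefore preserves the curve $\partial D'$ and each of its sides. After capping off, it induces mapping classes of $S'$ and of the torus, and these lie in finite groups. On a subgroup of finite index both are trivial. By \eqref{eq:birman}, such a boundary map is a push on the side of $S'$. On the side of $T$ it is a power of the twist about $\partial D'$, because the kernel of $\MCG(T\rel\partial T)\to\MCG_+(S^1\times S^1)$ is generated by that twist. The twist also lies in $P(\Pi(S'))$.
\end{proof}

\begin{theorem}\label{thm:nfg}
There is a connected foam whose mapping class group is not finitely generated.
\end{theorem}

\begin{proof}
Let $Z$ be obtained from $A(g)$ by attaching two copies of $W'$ along $\Sigma'$ and two copies of $W$ along $\Sigma$. This is a foam with singular surfaces $\Sigma'$, $\Sigma$ and $\partial_+C$.

Let $\Gamma\subset\MCG(Z)$ consist of the classes that preserve each singular surface and each complementary component, are trivial in $\MCG(\Sigma)$, and restrict on $\Sigma'$ to an element of $P(\Pi(S'))$. By Lemma \ref{lem:cap} and the finiteness of $\MCG(W)$, the subgroup $\Gamma$ has finite index. If $P(\xi)$ is trivial in $\MCG(\Sigma')$, then $\bar\xi=1$, by Lemma \ref{lem:detect} with $\theta$ the identity of $\pi_1(S')$. So there is a homomorphism
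\[
\psi\colon\Gamma\to\pi_1(S')
\]
that sends a class restricting to $P(\xi)$ to $\bar\xi$.

We claim that the image of $\psi$ is $\ker g_*$. If $g_*(\bar\xi)=1$, then Lemma \ref{lem:extend} gives a homeomorphism of $A(g)$ that is $P(\xi)$ on $\Sigma'$ and the identity on $\Sigma$. It extends over the copies of $W'$ by Lemma \ref{lem:cap}, and over the copies of $W$ by the identity. So $\bar\xi$ is in the image.

Conversely, let $\Phi$ represent an element of $\Gamma$ that restricts to $P(\xi)$. It preserves $A(g)$, and $\Phi_*\circ\iota$ is conjugate to $\iota$. By Lemma \ref{lem:pi1}(1), the image of $\iota'$ lies in that of $\iota$, so $\Phi_*\circ\iota'$ is conjugate to $\iota'$. Thus $\iota'\circ P(\xi)_*$ is conjugate to $\iota'$. Now apply $\rho_g$. Since $\pi_1(S)$ has trivial center, Lemma \ref{lem:detect} gives $g_*(\bar\xi)=1$. This proves the claim.

The group $\ker g_*$ is a non-trivial normal subgroup of infinite index in the fundamental group of a closed hyperbolic surface. Such a subgroup is not finitely generated. Hence neither $\Gamma$ nor $\MCG(Z)$ is finitely generated.
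\end{proof}

\end{document}
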